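\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\f}{\mathbf f}
\newcommand{\h}{\mathbf h}
\newcommand{\cu}{\square}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\osc}{osc}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\title{Superdiffusive scaling limit for a Brownian particle\\ in a planar self-similar incompressible random drift}
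\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a diffusion in the plane whose drift is the curl of a mollified fractional Brownian field with Hurst exponent $\gamma$. For every $\gamma\in(0,\frac12]$ we show that the quenched variance at time $t$ is of order $t^{2/(2-\gamma)}$, as predicted by Bouchaud and Georges, and that the rescaled process has a quenched scaling limit. The limit is a genuinely random motion whose law is determined by the unmollified field. It depends neither on the molecular diffusivity nor on the mollifier, and the resolvents converge at an algebraic rate. The proof uses no small parameter. It rests on a rigidity theorem, derived from the geometry of the streamlines: a steady scalar of critical regularity which dissipates no energy is constant.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

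\section{Introduction}

\subsection{Superdiffusive scaling limit}

This paper concerns the behavior at large times of the solution of
\begin{equation}\label{e.sde}
dX_t=\f(X_t)\,dt+\sqrt{2\nu}\,dW_t\quad\text{in }\R^2,\qquad \f=\nabla^\perp\psi,\qquad \psi=\Psi*\eta .
\end{equation}
Here $\nu>0$ is the molecular diffusivity, $W$ is a Brownian motion, $\eta\in C_c^\infty(B_1)$ is a probability density, and $\Psi$ is the \emph{fractional Brownian field}: the centered Gaussian field with
\[
\Psi(0)=0,\qquad \E\bigl[(\Psi(x)-\Psi(y))^2\bigr]=|x-y|^{2\gamma}.
\]
The drift $\f$ is smooth, stationary and divergence-free, with correlations of order $|x-y|^{2\gamma-2}$. We write $\P,\E$ for the law of the field and $\bP^x,\bE^x$ for the quenched law of $X$ started at $x$.

Renormalization group heuristics \cite{BCGLD,BG} predict that $|X_t|$ grows like $t^{1/(2-\gamma)}$. One is therefore led to the process $\ep X_{t/\ep^{2-\gamma}}$. Its generator is
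\begin{equation}\label{e.Lep}
L^\ep:=\nu\ep^\gamma\Delta+\nabla^\perp(\Psi*\eta_\ep)\cdot\nabla,\qquad \eta_\ep:=\ep^{-2}\eta(\cdot/\ep),
\end{equation}
with $\Psi$ replaced by the field $\ep^\gamma\Psi(\cdot/\ep)$, which has the same law. Let $\bP_\ep$ be the law on $C([0,\infty);\R^2)$ of the diffusion generated by \eqref{e.Lep} and started at the origin.

\begin{theoremA}[Quenched superdiffusive scaling limit]\label{t.A}
Let $\gamma\in(0,\frac12]$. There is a random probability measure $\bP_\Psi$ on $C([0,\infty);\R^2)$, which is a measurable function of $\Psi$ and does not depend on $\nu$ or $\eta$, such that
\begin{equation}\label{e.limit}
\bP_\ep\to\bP_\Psi\quad\text{weakly, in $\P$-probability, as }\ep\to0.
\end{equation}
Moreover, there is $C(\gamma,\nu,\eta)<\infty$ such that, for all $t\ge1$ and $\delta\in[t^{-1/2},1]$,
\begin{gather}
\E\,\bE^0\bigl[|X_t|^2\bigr]\le Ct^{2/(2-\gamma)},\label{e.msd}\\
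\E\Bigl[\sup_{y\in\R^2}\bP^0\bigl[|X_t-y|\le\delta t^{1/(2-\gamma)}\bigr]\Bigr]\le C\delta^{\gamma/4}.\label{e.spread}
\end{gather}
\end{theoremA}

By Chebyshev's inequality, outside an event of probability $C\delta^{\gamma/4}$ the quenched variance and second moment of $X_t$ both lie between $\frac12\delta^2t^{2/(2-\gamma)}$ and $\delta^{-1}t^{2/(2-\gamma)}$. This is the Bouchaud--Georges law, with no logarithmic loss. By \eqref{e.spread}, for each $t>0$ the law of the position at time $t$ under $\bP_\Psi$ almost surely has no atoms. The motion thus remains random although the noise in \eqref{e.Lep} vanishes, a phenomenon known as spontaneous stochasticity.

Annealed superdiffusive bounds for Gaussian drifts with slowly decaying correlations were proved by Komorowski and Olla \cite{KO}. In the borderline case $\gamma=0$ the variance grows like $t(\log t)^{1/2}$ \cite{TV,CHT,CMOW}, and Armstrong, Bou-Rabee and Kuusi \cite{ABK24} proved a quenched invariance principle with a Brownian limit. In \cite{ABK26a}, which is the closest earlier work, the same authors proved the law $t^{2/(2-\gamma)}$ and a H\"older estimate in every dimension $d\ge2$, provided that $\gamma$ is sufficiently small. They compare the generator to a multiple of the Laplacian, with an error which is small with $\gamma$ but does not decay with the scale. Their paper \cite{ABK26b} constructs a scaling limit for a different, reversible, model. For the randomly oriented Manhattan lattice, a discrete relative of the case $\gamma=\frac12$, transience was proved by Bou-Rabee and Peres \cite{BP}.

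In the plane, Theorem~\ref{t.A} goes beyond \cite{ABK26a} in two ways. It holds on an explicit interval of exponents, with no smallness assumption. It also gives the existence and universality of the scaling limit, which to our knowledge was not known for \eqref{e.sde} for any $\gamma>0$. A unique limit of vanishing diffusivity is known for velocity fields that are white in time \cite{LR}, but it can fail for deterministic rough fields \cite{AV,CCS}. We prove nothing for $\gamma>\frac12$ or in higher dimensions.

\subsection{Quantitative convergence of the resolvents}

We call a random field \emph{stationary} if it is stationary jointly with the increments of $\Psi$. The probability space may be enlarged, so that a periodic function with an independent uniform shift is an example. The limit \eqref{e.limit} will follow from the next estimate.

\begin{theoremA}[Algebraic rate of convergence]\label{t.B}
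Let $\gamma\in(0,\frac12]$. There are $\alpha>0$ and $C<\infty$, depending on $(\gamma,\nu,\eta)$, with the following property. For every stationary $f$ with $|f|\le1$ there is a stationary $u$, which does not depend on $\nu$ or $\eta$, such that
\[
\E\bigl|(1-L^\ep)^{-1}f(0)-u(0)\bigr|\le C\ep^\alpha\qquad\text{for all }\ep\in(0,1].
\]
\end{theoremA}

\subsection{Large-scale regularity}

Let $L=\nu\Delta+\f\cdot\nabla$ and $L^*=\nu\Delta-\f\cdot\nabla$. A \emph{square} is a translate of $\cu_n:=[-\frac123^n,\frac123^n]^2$ with $n\in\Z$, and $tQ$ is the concentric dilate of a square $Q$. The following estimates say that $L$ has diffusivity $R^\gamma$ on the length scale $R$.

\begin{theoremA}[Large-scale regularity]\label{t.C}
Let $\gamma\in(0,\frac12]$ and $p\in[1,\infty)$. There are $\alpha>0$ and $C<\infty$, and for each square $Q$ of side $R\ge1$ a random variable $\mathcal X$ with $\E[\mathcal X^p]\le C$, such that the following hold.
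\begin{enumerate}
\item \underline{Poincar\'e inequality.} For every $u\in H^2(27Q)$,
\begin{equation}\label{e.poincare}
\osc(u,Q)^2\le\mathcal XR^{2-\gamma}\fint_{27Q}\bigl(\nu|\nabla u|^2+R^{2-\gamma}|Lu|^2\bigr).
\end{equation}
\item \underline{H\"older estimate.} If $Lu=0$ in $4Q$, $x\in3Q$ and $1\le r\le R$, then
\[
\osc(u,x+r\cu_0)\le\mathcal X(r/R)^\alpha\osc(u,4Q).
\]
\item \underline{Green function.} The diffusion is transient, and its Green function satisfies
\begin{equation}\label{e.green}
\E[G(x,y)^p]^{1/p}\le C|x-y|^{-\gamma}\qquad\text{for all }x\ne y.
\end{equation}
\end{enumerate}
\end{theoremA}

\subsection{Heuristic arguments}

Eddies of size $R$ have speed $R^{\gamma-1}$. They produce a diffusivity $R^\gamma$ if the particle forgets its streamline within one turnover time. The obstruction is a nonconstant function $w$ which is transported by the flow without dissipation. Such a function is constant along the level curves of $\Psi$.

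Look at $w$ in a unit square, at resolution $\rho$. A level curve of $\Psi$ meets at least $\rho^{-1-\beta}$ squares of side $\rho$, for some $\beta>0$. We will see that, in effect, an entire family of long level curves can be traversed by visiting $\rho^{-\max\{\gamma,1-\gamma\}}$ squares. By the Cauchy--Schwarz inequality, the sum of $\osc(w,Q)^2$ over all squares of side $\rho$ is then at least $\rho^{-\min\{\gamma,1-\gamma\}-\beta}$. If the diffusivity is already known to be $\rho^\gamma$ on the smaller scales, the same sum is at most of order $\rho^{-\gamma}$. For $\gamma\le\frac12$ these bounds are incompatible, and so the lower bound on the diffusivity passes from one scale to the next.

The same obstruction governs the scaling limit. The response of the resolvent to a change of the microscopic diffusivity $\kappa$ is measured by $\int\kappa\nabla u\cdot\nabla u^*$, where $u$ solves the equation and $u^*$ the adjoint equation. This is small if the energy measures $\kappa|\nabla u|^2$ and $\kappa|\nabla u^*|^2$ are nearly singular with respect to each other. Now $u\pm u^*$ dissipates at the signed rate $\kappa|\nabla u|^2-\kappa|\nabla u^*|^2$. If the two measures agreed in some square, both of these functions would have to be constant there. So the measures differ by a definite amount on a positive fraction of the scales, which makes them singular in the limit.

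\subsection{An outline of the rigorous proof}

Section~\ref{s.geometry} establishes three properties of the level sets of $\Psi$. Section~\ref{s.rigidity} deduces from them the deterministic rigidity statement, Proposition~\ref{p.rigid}. It is applied in Section~\ref{s.poincare} to prove a Poincar\'e inequality by induction on the scale, and Theorem~\ref{t.C} follows in Section~\ref{s.regularity}. It is applied a second time in Section~\ref{s.resolvent} to prove Theorem~\ref{t.B}. The consequences for the process are drawn in Section~\ref{s.process}.

Several ideas are borrowed. The lower bound on the length of level curves adapts the argument by straight runs of Aizenman and Burchard \cite{AB}. Lemma~\ref{l.size} and the counting in Step~3 of Proposition~\ref{p.rigid} are modeled on the restriction theorem of Angel, Balka, M\'ath\'e and Peres \cite{ABMP}, in which the exponent $\max\{\gamma,1-\gamma\}$ appears in one dimension. The analysis of planar transport along level curves goes back to \cite{ABC}, and Step~2 of Proposition~\ref{p.rigid} is akin to the factorization of H\"older maps through trees \cite{Zust}. The use of Hellinger integrals to prove singularity is due to Kakutani \cite{Kak}.

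\subsection{Notation}

We fix $\gamma\in(0,\frac12]$. Unless indicated by a subscript or by the statement, constants $c,C$ depend only on $\gamma$ and an upper bound for $\nu+\nu^{-1}+\|\eta\|_{C^1}$. The letters $k$ and $\rho$ always denote integer powers of $3$. The \emph{grid squares} of side $\rho$ are the sets $\rho(z+\cu_0)$ with $z\in\Z^2$, and $\cD_\rho$ is the family of those contained in $\cu_1$. We set
\[
\osc(w,E):=\sup_Ew-\inf_Ew,\qquad (w)_E:=\fint_Ew,\qquad S(w,\rho):=\sum_{Q\in\cD_\rho}\osc(w,Q)^2 .
\]
The H\"older seminorm of exponent $\frac34\gamma$ on $\cu_1$ is written $[g]$.

If $Q$ has center $z$ and side $R$, the \emph{coordinates of $Q$} are those in which $Q$ becomes $\cu_0$. In these coordinates $R^{2-\gamma}L$ becomes
\[
L_Q=\kappa\Delta+\nabla^\perp\psi_Q\cdot\nabla,\qquad\kappa=\nu R^{-\gamma},\qquad\psi_Q=R^{-\gamma}\bigl(\psi(z+R\,\cdot)-\psi(z)\bigr),
\]
and the \emph{energy measure} of a function $w$ is $\mu_w:=\kappa|\nabla w|^2dx$.

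We use the following standard facts, for which see \cite{KLO}. The environment seen from the particle is a stationary Markov process, whose semigroup is strongly continuous and contractive on $L^2(\P)$. If $f$ is stationary with all moments finite, then so are $u=(\lambda-L)^{-1}f$ and $\nabla u$. One may integrate by parts under $\E$, and in particular $\lambda\E[u^2]+\nu\E[|\nabla u|^2]=\E[fu]$.

\section{Level sets of the stream function}\label{s.geometry}

We say that an event depending on $k$ holds \emph{with overwhelming probability} if it fails with probability $O(k^{-p})$ for every $p$. This notion is stable under union bounds over $k^C$ events. For each $\theta\in(0,\gamma)$, with overwhelming probability
\begin{equation}\label{e.holder}
|\Psi(x)-\Psi(y)|\le k^\theta|x-y|^{\gamma-\theta}\qquad\text{for all }x,y\in\cu_2 .
\end{equation}
Let $\beta\in(0,\gamma)$ be the exponent given by Lemma~\ref{l.long} below, and put
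\[
b:=\lceil8/\gamma\rceil,\qquad m:=\lceil2(b+5)/\beta\rceil,\qquad K:=k^m,\qquad r_j:=k^{-j}.
\]
A function $g\in C(\cu_1)$ is \emph{$k$-regular} if the following hold for all $h\in\R$ and $0\le j<m$.
\begin{itemize}
\item[(R1)] Each square of $\cD_{r_j}$ contains at most $k^{2-\gamma+\beta}$ squares of $\cD_{r_{j+1}}$ which meet $\{|g-h|\le r_{j+1}^\gamma\}$.
\item[(R2)] Each path in $\{|g-h|\le r_{j+1}^\gamma\}$ of diameter at least $\frac12r_j$ meets at least $k^{1+\beta}$ squares of $\cD_{r_{j+1}}$.
\item[(R3)] At most $k^b$ components of $\{g>h\}$ contain a path of diameter at least $k^{-1}$ on which $g\ge h+K^{-1}$.
\end{itemize}

\begin{proposition}\label{p.regular}
With overwhelming probability, every $g\in C(\cu_1)$ with $|g-\Psi|\le2K^{-2}$ is $k$-regular.
\end{proposition}

This follows from the three lemmas below. The first two are applied, by self-similarity and a union bound, in the coordinates of each square of $\cD_{r_j}$.

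\begin{lemma}\label{l.size}
With overwhelming probability, for every $h$, at most $k^{2-\gamma+\beta}$ grid squares of side $k^{-1}$ in $\cu_0$ meet $\{|\Psi-h|\le2k^{-\gamma}\}$.
\end{lemma}

\begin{proof}
By \eqref{e.holder}, $|\Psi-h|\le k^{-\gamma+\beta/4}$ at the center of each such square. For a center $x$, let $N_x$ count the centers $y$ to its right in the same row with $|\Psi(y)-\Psi(x)|\le2k^{-\gamma+\beta/4}$. Along the row, $\Psi$ is a fractional Brownian motion. By its moving average representation, the conditional variance at $s+t$ given the increments up to $s$ is at least $ct^{2\gamma}$. Successive conditioning gives, for every integer $q\ge1$,
\[
\E\binom{N_x}q\le\Bigl(\sum_{i=1}^kCk^{\beta/4}i^{-\gamma}\Bigr)^q\le\bigl(Ck^{1-\gamma+\beta/4}\bigr)^q.
\]
Thus $\max_xN_x+1\le k^{1-\gamma+\beta}$ with overwhelming probability. Sum over the $k$ rows.
\end{proof}

\begin{lemma}[Level curves are long]\label{l.long}
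There is $\beta\in(0,\gamma)$ such that, with overwhelming probability, for every $h$, no path in $\cu_1\cap\{|\Psi-h|\le2k^{-\gamma}\}$ of diameter at least $\frac14$ can be covered by $k^{1+\beta}$ grid squares of side $k^{-1}$.
\end{lemma}

\begin{proof}
Let $q:=\lceil132/\gamma\rceil$, let $\Lambda$ be a large multiple of $q$ depending only on $\gamma$, and define $\beta$ by $1+\Lambda^{-1}=\Lambda^{12\beta}$. Set $d_j:=k^{-\beta}\Lambda^{-j}$ and let $\ell$ be the largest integer with $d_\ell\ge k^{\beta-1}$. Fix an arbitrary integer $J\ge1$. We take $k$ large in terms of $J$ and $\Lambda$. In particular $\Lambda^\ell\ge k^{1/2}$.

\step1 Chains of straight arcs. Suppose that a path violates the claim. Choose $J$ points on it at mutual distances at least $1/(4J)$. The union of the covering squares that meet the path is connected, and on it $|\Psi-h|\le k^{-\beta\gamma/2}d_\ell^\gamma$ by \eqref{e.holder}. From each of the $J$ points, draw in this union a polygonal arc of length at most $2k^\beta$, stopped when it first reaches distance $d_0$ from its start.

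Each arc is the root of a tree. A node of generation $j$ is a subarc stopped on first reaching distance $d_j$ from its start. We cut it at the successive times at which it has moved a distance $d_{j+1}$, and the complete pieces are its children. There are at least $\Lambda$ children. Call the node \emph{straight} if there are exactly $\Lambda$.

If every chain from the root to generation $\ell$ passed through $\ell/2$ nodes of generation less than $\ell$ which are not straight, then a chain built by choosing children uniformly would end at a given node with probability at most $\Lambda^{-\ell}(1+\Lambda^{-1})^{-\ell/2}$. The arc would then have length at least $d_0(1+\Lambda^{-1})^{\ell/2}\ge k^{2\beta}$, which is false. So each of the $J$ trees has a chain with at least $\ell/2$ straight nodes.

\step2 Description of a straight node. Let $p_0,\dots,p_\Lambda$ be its cutting points, $e_i$ the directions of its steps, and $e$ the direction of $p_\Lambda-p_0$. Since $|p_\Lambda-p_0|\ge(\Lambda-1)d_{j+1}$, we have $\sum|e_i-e|^2\le2$, and so $|p_i-p_0-id_{j+1}e|\le d_j\sqrt{2/\Lambda}$. Round $p_0$ to a point $z\in d_{j+1}\Z^2$ and $e$ to one of $\Lambda$ equally spaced directions $e'$. For $0\le i\le q$ put $z_i:=z+(i/q)d_je'$, which is within $2d_j\Lambda^{-1/2}$ of $p_{i\Lambda/q}$. Define
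\[
\xi_i:=d_j^{-\gamma}\bigl(\Psi(z_i)-\Psi(z_{i-1})\bigr),\qquad
Y:=d_j^{-\gamma}\max_i\sup_{|y-z_i|\le2d_j\Lambda^{-1/2}}|\Psi(y)-\Psi(z_i)|.
\]
Then $|\xi_i|\le2Y+2k^{-\beta\gamma/2}$ for $1\le i\le q$. Hence the node is of one of two types: either $Y\ge\Lambda^{-\gamma/4}$, or $\max_i|\xi_i|\le3\Lambda^{-\gamma/4}$.

Record for each node of a chain its rounded starting point and, if it is straight, its direction $e'$ and type. There are at most $\Lambda^\ell$ choices for the first starting point and $C\Lambda^5$ further choices per generation. So the $J$ chains have at most $\Lambda^{7J\ell}$ records. In each record, some $N\ge J\ell/4$ straight nodes have the same type.

\step3 The probability of a record. Consider increments of $\Psi$ over distances at most $d_j$ and $d_{j'}$, divided by $d_j^\gamma$ and $d_{j'}^\gamma$ respectively. Since $t\mapsto t^{2\gamma}$ is subadditive, their covariance is at most $\Lambda^{-\gamma|j-j'|}$ in absolute value. If they belong to different chains it is at most $C_Jk^{-\beta}$, since $|x|^{2\gamma}$ is smooth away from the origin. For a given node, these bounds sum over all other nodes to at most $C\Lambda^{-\gamma}$.

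The vector $(\xi_1,\dots,\xi_q)$ of one node has covariance matrix at least $c_qI$. For large $\Lambda$ the joint covariance matrix over $N$ nodes is therefore at least $\frac12c_qI$. Bounding the density, we find that $N$ nodes are of the second type with probability at most $(C_q\Lambda^{-\gamma/4})^{qN}\le\Lambda^{-32N}$. The sum of $Y$ over $N$ nodes has mean at most $C_qN\Lambda^{-\gamma/2}$ and is a supremum of centered Gaussians of variance at most $CN\Lambda^{-\gamma}$. By Gaussian concentration, $N$ nodes are of the first type with probability at most $\exp(-cN\Lambda^{\gamma/2})\le\Lambda^{-32N}$.

The sum over all records is at most $\Lambda^{-J\ell}\le k^{-J/2}$. Since $\beta$ does not depend on $J$, the lemma follows.
\end{proof}

\begin{lemma}[Few crossings]\label{l.few}
With overwhelming probability, for every $h$, at most $k^b$ components of $\cu_1\cap\{\Psi>h\}$ contain a path of diameter at least $k^{-1}$ on which $\Psi\ge h+(2K)^{-1}$.
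\end{lemma}

\begin{proof}
Divide $\cu_1$ into $9k$ vertical strips of width $1/(3k)$, and likewise into horizontal ones. Each path in question crosses one of them. It suffices to fix a vertical strip $V$ and to rule out $n\ge k^{b-1}/18$ such paths $\pi_1,\dots,\pi_n$ which cross $V$ from left to right, stay in $V$, and lie in distinct components.

Fix an integer $q\ge1$, and let the lines $\{x_1=t_l\}$, $0\le l\le q$, divide $V$ into equal parts. Choose nonnegative $\varphi_1,\dots,\varphi_q\in C_c^\infty(\R^2)$ with $\varphi_l=1$ on $V\cap\{x_1=t_l\}$, $\varphi_l=0$ on $\{x_1\le t_{l-1}\}$ and $\|\varphi_l\|_{H^2}\le C_qk^2$. The spectral density of $\Psi$ is a multiple of $|p|^{-2-2\gamma}$. Hence $(\int\varphi_l\,d\sigma)^2\le C\|\varphi_l\|_{H^2}^2\operatorname{var}(\int\Psi\,d\sigma)$ for every finitely supported $\sigma$ of total mass zero. We may therefore write, up to an irrelevant additive constant,
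\[
\Psi=\Psi'+c_qk^{-2}\sum_{l=1}^q\xi_l\varphi_l,
\]
where $\Psi'(0)=0$ and the $\xi_l$ are standard Gaussians, independent of each other and of $\Psi'$. For $h'\in\R$ and a point $x$ on the left side of $V$, let $T_l(x,h')$ be the infimum of the values of $\xi_l$ for which a path in $V\cap\{x_1\le t_l\}\cap\{\Psi\ge h'\}$ joins $x$ to $\{x_1=t_l\}$. This is a function of $\Psi',\xi_1,\dots,\xi_{l-1}$. Thus
\begin{equation}\label{e.threshold}
\P\bigl[0\le\xi_l-T_l(x,h')\le(c_qk)^{-1}\text{ for }1\le l\le q\bigr]\le(c_qk)^{-q}.
\end{equation}

Suppose that the paths exist and that $\sup_{\cu_1}|\Psi|+[\Psi]\le k$. Order the paths by their starting points. They are disjoint, so their first hitting points on each line $\{x_1=t_l\}$ are in the same order. By averaging there is $1<i<n$ such that, for every $l$, the segment $I_l$ between the first hitting points of $\pi_{i-1}$ and $\pi_{i+1}$ has length at most $C_qk^{1-b}$. This segment contains a point where $\Psi\le h$, so $\Psi\le h+k^{-3}$ on $I_l$.

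Pick $h'\in(4K)^{-1}\Z$ with $h<h'\le h+(4K)^{-1}$. In a fixed net of mesh $K^{-4/\gamma}$ on the left side of $V$, pick a point $x$ nearest to the start of $\pi_i$. It is joined to $\pi_i$ along that side within $\{\Psi\ge h'\}$, so $\xi_l\ge T_l(x,h')$ for all $l$. On the other hand, a path from $x$ in $V\cap\{\Psi\ge h'\}$ cannot meet $\pi_{i\pm1}$, so it can first hit $\{x_1=t_l\}$ only in $I_l$. Decreasing $\xi_l$ by $(c_qk)^{-1}$ or more shrinks $\{\Psi\ge h'\}$ and removes $I_l$ from it. So the event in \eqref{e.threshold} occurs. There are at most $k^C$ pairs $(x,h')$, with $C$ independent of $q$, and $q$ is arbitrary.
\end{proof}

\section{Rigidity of scalars without dissipation}\label{s.rigidity}

This section is deterministic. In the following statement $D$ is the rate of dissipation. It may change sign, and it is assumed to be small only in a weak sense.

\begin{proposition}[Rigidity]\label{p.rigid}
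There are constants $A\ge4/\gamma$ and $k_*$, depending only on $\gamma$, with the following property. Let $k\ge k_*$ and let $g$ be smooth and $k$-regular with $[g]\le k$. Then no continuous function $w:\cu_1\to[0,1]$ satisfies all of the following.
\begin{itemize}
\item[(a)] There are connected sets $E_0\subseteq\{w=0\}$ and $E_1\subseteq\{w=1\}$ which meet $\cu_0$ and have diameter at least $k^{-1}$.
\item[(b)] $S(w,\rho)\le\rho^{-\gamma-\beta/4}$ for all $\rho\le K^{-1}$.
\item[(c)] There are a vector field $\h$ and a function $D$ on $\cu_1$, with $\int|\h|\le K^{-A}$ and $\int|D|\le K$, such that in $\{0<w<1\}$ both $w$ and $\h$ are smooth and
\[
\nabla^\perp g\cdot\nabla w=\nabla\cdot\h,\qquad D=\h\cdot\nabla w .
\]
\item[(d)] For some $\rho_*\le K^{-A}$,
\[
\sum_{Q\in\cD_{\rho_*}}\Bigl(\Bigl|\int_QD\Bigr|+\osc(w,Q)\int_Q|D|\Bigr)\le K^{-A}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
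Put $A_0:=\lceil32/\gamma\rceil$, $N:=K^{A_0}$, $r:=N^{-A_0}$, $\delta:=r^2$ and $A:=8A_0^2$, so that $K^{-A}=\delta^4$. Suppose that $w$ exists.

\step1 An ordered family of level curves. By Sard's theorem there is $c_0\in(0,\delta)$ such that the numbers $c_i:=c_0+i\delta$, $0\le i<\delta^{-1}$, are regular values of $w$ and of $w|_{\partial\cu_1}$, and are not attained at the corners. The sets $\{w=c_i\}$ consist of finitely many disjoint smooth curves, each of which is closed or joins two boundary points. These curves cut $\cu_1$ into regions, which are the vertices of a tree whose edges are the curves. Follow the path in this tree from the region containing $E_0$ to the region containing $E_1$. Consecutive curves on it have equal or adjacent levels.

For $1\le i<\delta^{-1}$, let $\Gamma_i$ be the first curve of level $c_i$ on this path, $\Gamma_i'$ the curve before it, and $B_i$ the region between the two. Then $\Gamma'_i$ has level $c_{i-1}$, and $c_{i-1}<w<c_i$ in $B_i$. The curves are ordered as
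\[
\Gamma_1'<\Gamma_1\le\Gamma_2'<\Gamma_2\le\cdots,
\]
and a connected set which meets two of them meets all those in between. Each curve separates $E_0$ from $E_1$. So it either surrounds one of these sets or joins $\cu_0$ to $\partial\cu_1$, and its diameter is at least $k^{-1}$.

\step2 We claim that
\begin{equation}\label{e.streamline}
\osc(g,\Gamma_i)\le K^{-1}\qquad\text{for at least }\tfrac12\delta^{-1}\text{ indices }i.
\end{equation}
Let $\cL$ be the part in $\cu_1$ of a grid of horizontal and vertical lines with spacing $N^{-1}$. If this grid is shifted uniformly at random, it meets a given square of side $\rho$ with probability at most $2N\rho$. By (b) and the Cauchy--Schwarz inequality, $\rho\sum_{Q\in\cD_\rho}\osc(w,Q)\le3\rho^{-5\gamma/8}$ for $\rho\le r$. We can thus choose the shift so that
\begin{equation}\label{e.lines}
\int_{\cL}|\h|\le CN\delta^4,\qquad
\sum_{\substack{Q\in\cD_{\rho_*}\\Q\cap\cL\ne\emptyset}}\int_Q|D|\le CNK\delta^4,\qquad
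\sum_{\rho\le r}\rho^{3\gamma/4}\sum_{\substack{Q\in\cD_\rho\\Q\cap\cL\ne\emptyset}}\osc(w,Q)\le CNr^{\gamma/8}.
\end{equation}
Let $\Phi_i$ increase smoothly from $0$ to $1$, with $\Phi_i'$ compactly supported in $(c_{i-1},c_i)$ and $|\Phi_i^{(l)}|\le C\delta^{-l}$ for $l\le3$. Let $v_i$ be the smooth function which equals $\Phi_i(w)$ in $B_i$ and is constant on each component of the complement of $B_i$. Then $v_i=0$ on $\Gamma_i'$ and $v_i=1$ on $\Gamma_i$. For a segment $I$ we have $v_i(I)\cap(0,1)\subseteq\Phi_i(w(I))$, and so $\osc(v_i,I)\le C\delta^{-1}\osc(w,I)$.

A \emph{rung} of index $i$ is a segment $\sigma\subseteq\cL$ of length at most $r$ which runs from a point $z_\sigma\in\Gamma_i'$ to $\Gamma_i$ and meets these curves only at its endpoints. Rungs of different indices have disjoint interiors. Comparing successive Riemann sums, as in Young integration, gives
\begin{equation}\label{e.young}
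\Bigl|\int_\sigma g\,dv_i-g(z_\sigma)\Bigr|\le Ck\delta^{-1}\sum_I|I|^{3\gamma/4}\osc(w,I),
\end{equation}
where $I$ ranges over $\sigma$ and all segments obtained from it by repeated trisection.

Discard the index $i$ if the left side of \eqref{e.young} exceeds $K^{-2}$ for one of its rungs. To count such indices, sum \eqref{e.young} over one rung for each of them. A segment $I$ with $\rho/3<|I|\le\rho$ is covered by two squares of $\cD_\rho$, and each square is used at most $C$ times. By \eqref{e.lines}, at most $CK^3Nr^{\gamma/8}\delta^{-1}\le\frac18\delta^{-1}$ indices are discarded. Next cut $\cL$ into at most $CN/r$ segments of length $r$, and discard $i$ if one of them meets $\Gamma_i$ but not $\Gamma_i'$. By Step~1 each segment accounts for at most one index, so we lose at most another $\frac18\delta^{-1}$.

Let $i$ be a remaining index. Every point of $\Gamma_i$ is within $2/N$ of $\Gamma_i\cap\cL$, and hence within $3/N$ of $z_\sigma$ for some rung $\sigma$ of index $i$. Since $[g]\le k$, it suffices to show that $|g(z_\sigma)-g(z_{\sigma'})|\le3K^{-2}$ for any two such rungs. This is clear if they intersect. Otherwise they form, together with arcs of $\Gamma_i'$ and $\Gamma_i$, the boundary of a Jordan domain $U$. By (c), the smooth vector field
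\[
\mathbf a:=\mathbf 1_{B_i}\Phi_i'(w)\bigl(g\nabla^\perp w+\h\bigr)
\qquad\text{satisfies}\qquad\nabla\cdot\mathbf a=\mathbf 1_{B_i}\Phi_i''(w)D .
\]
It vanishes on the two arcs. By \eqref{e.lines}, its flux across $\sigma$ is $\int_\sigma g\,dv_i+O(\delta)$, and similarly for $\sigma'$. Therefore
\[
\Bigl|\int_\sigma g\,dv_i-\int_{\sigma'}g\,dv_i\Bigr|\le C\delta+\Bigl|\int\zeta D\Bigr|,\qquad\zeta:=\mathbf 1_{U\cap B_i}\Phi_i''(w).
\]
We have $|\zeta|\le C\delta^{-2}$. Off $\cL$, the function $\Phi_i''(w)$ vanishes on the boundary of $U\cap B_i$. So $\osc(\zeta,Q)\le C\delta^{-3}\osc(w,Q)$ for every $Q\in\cD_{\rho_*}$ which does not meet $\cL$. Now (d) and \eqref{e.lines} give $|\int\zeta D|\le C\delta$. This proves \eqref{e.streamline}.

\step3 Counting squares. Let $n_j(i)$ be the number of squares of $\cD_{r_j}$ which meet $\Gamma_i$. By the pigeonhole principle there are a number $n$ and a set $\cI$ of at least $c/(\delta\log K)$ indices satisfying \eqref{e.streamline} such that $n\le n_m(i)<2n$ for $i\in\cI$. For $i\in\cI$ let $h_i$ be a value of $g$ on $\Gamma_i$. For $1\le j<m$, each square $Q\in\cD_{r_j}$ meeting $\Gamma_i$ provides a subarc in $3Q$ of diameter at least $\frac12r_j$. So (R2) gives $n_{j+1}(i)\ge ck^{1+\beta}n_j(i)$, and hence
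\begin{equation}\label{e.nj}
n_j(i)\le Cnk^{-(1+\beta)(m-j)},\qquad n\ge ck^{-2}K^{1+\beta}.
\end{equation}

Let $N_j$ be the number of squares of $\cD_{r_j}$ which meet $\bigcup_{i\in\cI}\Gamma_i$. Fix $1\le j<m$ and put $\theta:=r_{j+1}^\gamma\ge K^{-1/2}$. Split $\cI$ into blocks of consecutive elements, opening a new block as soon as $h_i$ differs by more than $\theta/2$ from its value at the first element of the current block. The curves of one block lie in a single set $\{|g-h|\le\theta\}$.

The first values of two consecutive blocks lie on opposite sides of some $h\in\frac14\theta\Z$, at distance at least $\theta/8\ge2K^{-1}$ from it. Two curves above the level $h$ which have a curve below it between them belong to different components of $\{g>h\}$. By (R3), a given $h$ therefore occurs at most $2k^b$ times. Since $\osc(g,\cu_1)\le Ck$, the number of blocks is at most $Ck^{b+1}\theta^{-1}\le Ck^{b+2+\gamma j}$.

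If a square meets curves of several blocks, then by Step~1 it meets the first curve of each of these blocks except possibly the earliest. So there are at most $N_j+Ck^{b+2+\gamma j}\max_{i\in\cI}n_j(i)$ pairs formed by a block and a square of $\cD_{r_j}$ meeting it. Applying (R1) to each pair and using \eqref{e.nj}, we get
\[
N_{j+1}\le k^{2-\gamma+\beta}\bigl(N_j+Cnk^{b+2+\gamma j-(1+\beta)(m-j)}\bigr).
\]
We iterate this from $N_1\le9k^2$. Since $\gamma\le1-\gamma$,
\begin{equation}\label{e.Nm}
N_m\le9k^2K^{2-\gamma+\beta}+Cnk^{b+2}\sum_{j=1}^{m-1}k^{\gamma j+(1-\gamma)(m-j)}\le Cnk^{b+2}K^{1-\gamma}.
\end{equation}

\step4 Conclusion. A square $Q$ meets at most $1+\delta^{-1}\osc(w,Q)$ of the curves $\Gamma_i$. Summing over $\cD_{1/K}$ gives
\[
\frac{cn}{\log K}\le\delta n|\cI|\le\delta N_m+N_m^{1/2}S(w,K^{-1})^{1/2}.
\]
The term $\delta N_m\le9\delta K^2$ is negligible. By \eqref{e.nj}, \eqref{e.Nm} and the choice of $m$,
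\[
S(w,K^{-1})\ge ck^{-b-5}K^{\gamma+\beta}\ge cK^{\gamma+\beta/2}.
\]
For large $k$ this contradicts (b).
\end{proof}

\section{The superdiffusive Poincar\'e inequality}\label{s.poincare}

\subsection{Good scales}

From now on $k_*$ may be enlarged in terms of $\nu$. Put $B:=24mA/\beta$ and let $Q$ be a square of side $R\ge1$. We define $\cK(Q)$ to be the least $k_0\ge k_*$ with the following property. For every $k\ge k_0$ and every square $Q'$ which, in the coordinates of $Q$, is a grid square in $\cu_4$ of side $\rho\in[k^{-B},1]$,
\begin{equation}\label{e.good}
[\psi_{Q'}]\le k,\qquad\text{and}\qquad\psi_{Q'}\text{ is $k$-regular if }\rho R\ge K^A .
\end{equation}

\begin{lemma}\label{l.scales}
For every $p<\infty$ we have $\E[\cK(Q)^p]\le C_p$. Moreover, there is $k_0(p)$ such that, for any squares $Q_1,\dots,Q_l$ with distinct sides, all at least $1$,
\[
\P\bigl[\cK(Q_i)>k_0\text{ for all }i\bigr]\le3^{-pl}.
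\]
\end{lemma}

\begin{proof}
Write $\Psi=\sum_{i\in\Z}\Psi_i$ modulo constants, where the independent stationary fields $\Psi_i$ carry the frequencies of size between $3^{-i}$ and $3^{1-i}$. Let $Q$ have side $3^n$. The variable
\[
Y_i:=3^{-\gamma i}\sup_{243Q}\bigl(|\Psi_i|+3^i|\nabla\Psi_i|\bigr)
\]
has Gaussian tails on the scale $C(1+|n-i|)^{1/2}$. If $Q'$ is as in \eqref{e.good} and has side $3^{n'}$, the shell $\Psi_i$ contributes at most $CY_i3^{-\gamma|i-n'|/4}$ to $[\Psi_{Q'}]$ and to $[\psi_{Q'}]$.

Let $k=3^\ell$, let $C_1$ be a large constant, and put $\Psi^\ell:=\sum_{|i-n|\le C_1\ell}\Psi_i$. Let $F_\ell(Q)$ be the event that $Y_i>k^{1/2}$ for some $|i-n|\le C_1\ell$, or that for some $Q'$ as above $\Psi^\ell_{Q'}$ is within $K^{-2}$, uniformly on $\cu_1$, of a function which is not $k$-regular. This event depends only on the shells with $|i-n|\le C_1\ell$. For large $C_1$ the other shells contribute at most $K^{-2}$ to $\Psi_{Q'}$ with overwhelming probability. So Proposition~\ref{p.regular} gives $\P[F_\ell(Q)]\le C_p3^{-p\ell}$ for every $p$.

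Suppose that no $F_{\ell'}(Q)$ with $\ell'\ge\ell$ occurs. Then $Y_i^2\le\max\{k,3^{1+|i-n|/C_1}\}$ for all $i$. It follows that $[\psi_{Q'}]\le Ck^{1/2}\le k$, and that the shells with $|i-n|>C_1\ell$ contribute at most $\frac12K^{-2}$ to $\psi_{Q'}$. If $3^{n'}\ge K^A$, mollification changes $\Psi^\ell_{Q'}$ by at most $Ck^{1/2}K^{-3}\le\frac12K^{-2}$. So \eqref{e.good} holds. We conclude that $\{\cK(Q)>3^{\ell_0}\}\subseteq\bigcup_{\ell\ge\ell_0}F_\ell(Q)$ whenever $3^{\ell_0}\ge k_*$, which proves the moment bound.

Let $Q_i$ have side $3^{n_i}$, and suppose that $F_{\ell_i}(Q_i)$ occurs, with $\ell_i\ge\ell_0$, for each $i$. By Vitali's covering lemma there is a set of indices for which the intervals $[n_i-C_1\ell_i,n_i+C_1\ell_i]$ are disjoint and $\sum\ell_i\ge l/(7C_1)$. The corresponding events are independent. Given $p'\ge1$, take $\ell_0$ so large that $\P[F_\ell]\le3^{-2p'\ell}$ for $\ell\ge\ell_0$. Summing over the set of indices and over the $\ell_i$ gives the bound $2^l3^{-p'l/(7C_1)}$. Choose $p'$ large.
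\end{proof}

\subsection{Induction on the scale}

A Lipschitz function $w$ is \emph{admissible} in a square $U$ if every component of every set $\{w\ge c\}$ or $\{w\le c\}$ meets $\partial U$, and if $w$ solves one of the equations $Lw=0$ and $L^*w=0$ in $\{\min_Uw<w<\max_Uw\}$. Solutions are admissible by the maximum principle. Admissibility is preserved by truncation and by restriction to a smaller square.

For a square $Q$ of side $R$, let $Z(Q)$ be the least constant such that
\[
\osc(w,Q)^2\le Z(Q)R^{-\gamma}\int_{9Q}\nu|\nabla w|^2\qquad\text{for all $w$ admissible in }9Q .
\]
For $1\le t\le9$ we have $\osc(w,Q)\le\osc(w,\partial(tQ))\le\int_{\partial(tQ)}|\nabla w|$. Integrating in $t$ gives
\begin{equation}\label{e.base}
Z(Q)\le CR^\gamma .
\end{equation}

\begin{proposition}\label{p.poincare}
Let $Q$ have side $R\ge1$ and put $M=M(Q):=(3\cK(Q))^{3mA}$. In the coordinates of $Q$, every grid square $Q'\subseteq\cu_3$ of side $\rho\le1$ satisfies $Z(Q')\le M\rho^{-\beta/8}$. That is, for $w$ admissible in $9Q'$,
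\begin{equation}\label{e.local}
\osc(w,Q')^2\le M\rho^{-\gamma-\beta/8}\mu_w(9Q').
\end{equation}
\end{proposition}

\begin{proof}
Suppose that a grid square $Q'\subseteq\cu_4$ of side $\rho\le1$ has $Z(Q')>M':=M\rho^{-\beta/8}$. Let $k$ be maximal with $K^{3A}\le M'$. Then $k\ge\cK(Q)\rho^{-1/B}$, and $\rho R\ge K^A$ by \eqref{e.base}. So $\psi_{Q'}$ is $k$-regular and $[\psi_{Q'}]\le k$.

Pass to the coordinates of $Q'$. After normalizing and truncating, we find an admissible $w:\cu_2\to[0,1]$ with $\osc(w,\cu_0)=1$ and $\mu_w(\cu_2)<1/M'\le K^{-3A}$. It satisfies condition (a) of Proposition~\ref{p.rigid}. It also satisfies (c) and (d), with $\h=\mp\kappa\nabla w$ and $D=\mp\kappa|\nabla w|^2$. Hence (b) fails. So for some $\rho'\le K^{-1}$,
\[
(\rho')^{-\gamma-\beta/4}<S(w,\rho')\le\frac{81}{M'}(\rho')^{-\gamma}\max_{Q''\in\cD_{\rho'}}Z(Q'').
\]
We have found $Q''\subseteq3Q'$, of side $\rho\rho'$ in the coordinates of $Q$, with $Z(Q'')>M(\rho\rho')^{-\beta/8}$. If we start from a square in $\cu_3$ and repeat this step, we stay in $\cu_4$ and reach arbitrarily small squares. This contradicts \eqref{e.base}.
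\end{proof}

By Lemma~\ref{l.scales} and \eqref{e.base}, all moments of $Z(Q)$ are bounded uniformly over all squares.

\section{Deduction of the large-scale regularity theorem}\label{s.regularity}

In this section a \emph{solution} is a solution of $Lu=0$ or of $L^*u=0$.

\begin{lemma}[Caccioppoli and Harnack inequalities]\label{l.harnack}
Let $Q$ have side at least $1$. In the coordinates of $Q$, every solution $u$ in $\cu_{-1}$ satisfies
\begin{equation}\label{e.cacc}
\mu_u(\cu_{-2})\le CM^4\osc(u,\cu_{-1})^2,
\end{equation}
and every positive solution in $\cu_{-1}$ satisfies $\max_{\cu_{-3}}u\le\exp(CM^C)\min_{\cu_{-3}}u$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $u\ge0$ and $w:=(1-u)_+$. We show that $\mu_w(\cu_{-2})\le CM^4$, which implies \eqref{e.cacc}. For $\frac19\le t<t'\le\frac13$, take a standard cutoff $\chi$ equal to $1$ on $t\cu_0$ and supported in $\frac12(t+t')\cu_0$. The equation gives
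\[
\int\chi\,d\mu_w=\frac12\int w^2\bigl(\kappa\Delta\chi\mp\nabla^\perp\psi_Q\cdot\nabla\chi\bigr).
\]
Write $w^2$ as its average over the grid squares of a side $\rho_0$ comparable to $(t'-t)/100$, plus the differences of its averages over successively finer grids. For a grid square $Q'\subseteq\cu_1$ of side $\rho$, Stokes' theorem gives
\[
\Bigl|\int_{Q'}\nabla^\perp\psi_Q\cdot\nabla\chi\Bigr|=\Bigl|\int_{\partial Q'}\psi_Q\,d\chi\Bigr|\le CM\rho^{1+3\gamma/4}\rho_0^{-1}.
\]
With \eqref{e.local} and the Cauchy--Schwarz inequality we obtain
\[
\mu_w(t\cu_0)\le CM\rho_0^{-2}+CM\rho_0^{-1}\sum_{\rho\le\rho_0}\rho^{3\gamma/4}\bigl(M\rho^{-5\gamma/4}\mu_w(t'\cu_0)\bigr)^{1/2}
\le\tfrac12\mu_w(t'\cu_0)+\frac{CM^4}{(t'-t)^4}.
\]
The usual iteration over an increasing sequence of radii removes the first term on the right.

\step2 Let $u>0$, with $\max_{\cu_{-3}}u=1$ and $\min_{\cu_{-3}}u\le2^{-J}$. For $1\le i\le J$ put $w_i:=(1-2^{i-1}u)_+$. By the maximum principle, $w_i$ takes the value $\frac14$ on $\partial(t\cu_{-3})$ for each $t\in[1,2]$. So for small $\rho$ it takes this value in at least $c/\rho$ grid squares of side $\rho$ in $2\cu_{-3}$. By Step~1 and \eqref{e.local}, the sum of $\osc(w_i,Q')^2$ over these squares is at most $CM^5\rho^{-5/8}$. If $\rho$ is a small multiple of $M^{-14}$, one of them has $\osc(w_i,Q')<\frac14$, and on it $2^{-i}<u<2^{1-i}$. Different $i$ give different squares. Hence $J\le\rho^{-2}\le CM^{28}$.
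\end{proof}

For a square $Q$ of side $3^n$ and $0\le4j\le n$, let $\omega_j(Q)$ be the least number such that
\[
\osc(u,x+\cu_{n-4j})\le\omega_j(Q)\osc(u,4Q)\qquad\text{for all }x\in3Q\text{ and all solutions $u$ in }4Q .
\]

\begin{lemma}\label{l.modulus}
For every $p<\infty$ there is $\alpha>0$ with the following property. If $j\ge1$ and the squares $Q_1,\dots,Q_l$ have sides at least $3^{4j}$ which differ from each other by factors of at least $3^{4j}$, then
\[
\P\bigl[\omega_j(Q_i)>3^{-\alpha j}\text{ for all }i\bigr]\le3^{-pjl}.
\]
\end{lemma}

\begin{proof}
Let $Q$ have side $3^n$ and let $x\in3Q$. For $n'=n,n-4,\dots,n-4j+4$, let $z_{n'}$ be the centers of nested triadic subsquares of $3Q$ of side $3^{n'-4}$ containing $x$. As $x$ varies there are $3^{8j+2}$ such sequences. If $\cK(z_{n'}+\cu_{n'})\le k_0$, Harnack's inequality gives
\[
\osc(u,x+\cu_{n'-4})\le3^{-2\alpha}\osc(u,x+\cu_{n'}),\qquad\alpha=\alpha(k_0)>0 .
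\]
So if $\omega_j(Q)>3^{-\alpha j}$, then $\cK>k_0$ for at least $j/2$ squares in one of the sequences. If this happens for every $Q_i$, we obtain at least $jl/2$ squares with distinct sides and $\cK>k_0$, chosen in one of at most $3^{11jl}$ ways. Apply Lemma~\ref{l.scales} with $2p+22$ in place of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.C}]
Lemma~\ref{l.modulus} gives $\E[\omega_j(Q)^p]^{1/p}\le3^{-\alpha j}+3^{-j}$. The H\"older estimate follows, with a smaller exponent, by summing over $j$.

Let $G_U$ be the Dirichlet Green function of $L$ or $L^*$ in a disc $U$. Fix $x\ne y$ in $U$, and put $t:=G_U(x,y)$ and $w:=\min\{G_U(\cdot,y),t\}$, extended by zero. Testing the equation with $w$ gives $\int\nu|\nabla w|^2=t$. By the maximum principle, $w$ is admissible in every square which does not contain $y$. Follow the ray from $x$ in the direction $x-y$ until it leaves $U$. For each $j$, cover its part at distance between $3^j$ and $3^{j+1}$ from $y$ by at most $C$ grid squares of side $3^{j-3}$. Denote all these squares by $Q_i$ and their sides by $R_i$. Then $t\le\sum_i\osc(w,Q_i)\le\sum_i(Z(Q_i)R_i^{-\gamma}t)^{1/2}$, that is,
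\begin{equation}\label{e.chain}
G_U(x,y)\le\Bigl(\sum_iZ(Q_i)^{1/2}R_i^{-\gamma/2}\Bigr)^2 .
\end{equation}
Taking moments and letting $U$ increase to $\R^2$ proves \eqref{e.green}.

Now work in the coordinates of $Q$ and take $U=B_7$, so that $\cu_2\subseteq U\subseteq\cu_3$. By \eqref{e.chain} and Proposition~\ref{p.poincare}, the Green function of $L_Q$ in $B_7$ is at most $CM|x-y|^{-5/8}$, which is square integrable. Hence every $u\in H^2(B_7)$ is the sum of a solution $u_0$ of $L_Qu_0=0$ and a function $u_1$, vanishing on $\partial B_7$, with
\begin{equation}\label{e.replace}
\|u_1\|_{L^\infty(B_7)}\le CM\|L_Qu\|_{L^2(B_7)},\qquad\mu_{u_1}(B_7)\le CM\|L_Qu\|_{L^2(B_7)}^2 .
\end{equation}
The same holds for the adjoint. Applying \eqref{e.local} to $u_0$ gives \eqref{e.poincare} with $\mathcal X=CM^2$.
\end{proof}

\section{Convergence of the resolvents}\label{s.resolvent}

The main result of this section says that the energy densities of the equation and of its adjoint are almost disjointly supported.

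\begin{proposition}[Singularity of the energy measures]\label{p.singular}
There are $\alpha>0$ and $C<\infty$ with the following property. Let $\ep\in(0,1]$ and $\lambda=\ep^{2-\gamma}$. Let $f,f^*$ be stationary and bounded by $1$, and put $u=\lambda(\lambda-L)^{-1}f$ and $u^*=\lambda(\lambda-L^*)^{-1}f^*$. Then
\[
\lambda^{-1}\E\bigl[|\nabla u||\nabla u^*|\bigr]\le C\ep^\alpha .
\]
\end{proposition}

The Cauchy--Schwarz inequality alone would give a bound of order one. We first show that a fixed amount is gained on each good scale.

\begin{lemma}\label{l.onestep}
Given $k_0$ and $\Lambda$, there are $\delta>0$ and $R_0<\infty$ with the following property. Let $Q$ have side at least $R_0$, and suppose that $\cK(Q)\le k_0$, $\omega_j(Q)\le\delta$ and $\rho_*:=3^{-4j}\le\delta$. In the coordinates of $Q$, let $L_Qu=0$ and $L_Q^*u^*=0$ in $\cu_2$, with $\mu_u(\cu_{-2})\ge1$ and $\mu_u(\cu_2)+\mu_{u^*}(\cu_2)\le\Lambda$. Then
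\[
\sum_{Q'\in\cD_{\rho_*}}|\mu_u(Q')-\mu_{u^*}(Q')|\ge\delta .
\]
\end{lemma}

\begin{proof}
Constants here may depend on $k_0$ and $\Lambda$. By \eqref{e.cacc}, $a:=\osc(u,\cu_{-1})\ge c$. By \eqref{e.local}, the oscillations of $u$ and $u^*$ on $4\cu_0$ are at most $C$, and
\begin{equation}\label{e.S}
S(u,\rho)+S(u^*,\rho)\le C\rho^{-\gamma-\beta/8}\qquad\text{for }\rho\le\tfrac13 .
\end{equation}
Let $k\ge k_0$ be large. By the maximum principle, each of the sets $\{u\le\min_{\cu_{-1}}u\}$ and $\{u\ge\max_{\cu_{-1}}u\}$ meets at least $ck$ grid squares of side $k^{-1}$ in $\cu_0$. By \eqref{e.S}, we can choose such squares $E_0$ and $E_1$, one for each set, on which the oscillations of $u$ and $u^*$ add up to at most $a/4$. For one choice of sign, $v:=u\pm u^*$ then satisfies $\min_{E_1}v-\max_{E_0}v\ge a/2$.

Let $w$ be the truncation to $[0,1]$ of $2a^{-1}(v-\max_{E_0}v)$. If $k$ is large, it satisfies conditions (a) and (b) of Proposition~\ref{p.rigid}. The identities in (c) hold with $g=\psi_Q$ and
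\[
\h=2a^{-1}\kappa(-\nabla u\pm\nabla u^*),\qquad D=4a^{-2}\kappa\bigl(|\nabla u^*|^2-|\nabla u|^2\bigr),
\]
and $\int|D|\le C\le K$. Now fix $k$. If $R_0$ is large, then $\psi_Q$ is $k$-regular and $\int|\h|\le C\kappa^{1/2}\le K^{-A}$. Finally, $\osc(w,Q')\le C\delta$ for $Q'\in\cD_{\rho_*}$. If the conclusion failed, the sum in (d) would be at most $C\delta$. For small $\delta$ this contradicts Proposition~\ref{p.rigid}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.singular}]
Let $3^{-N-1}<\ep\le3^{-N}$. Put $e:=\lambda^{-1}\nu|\nabla u|^2$ and define $e^*$ likewise. The energy identity gives $\E[e],\E[e^*]\le1$, so we may assume that $N$ is large. Since $|u|\le1$ and $|Lu|\le2\lambda$, the interior gradient estimate gives $|\nabla u(0)|\le C(1+\|\f\|_{L^\infty(B_1)})$. Hence
\begin{equation}\label{e.crude}
\E[e^2]+\E[(e^*)^2]\le C3^{4N}.
\end{equation}
Shift all the triadic grids by one independent vector, uniformly distributed in $\cu_N$. For $0\le n\le N$, let $P_n(x)$ be the square of side $3^n$ in the shifted grid which contains $x$. Write $P_n:=P_n(0)$, $a_n:=(e)_{P_n}$ and $a_n^*:=(e^*)_{P_n}$. The grids are stationary, so $\E[F(0)]=\E[(F)_{P_n}]$ for every nonnegative field $F$ which is stationary jointly with them.

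\step1 Choice of constants. Put $\tau:=9^{-4}/20$ and $\Lambda_0:=3^{30/\tau}$. Take $k_0$ and $\alpha_0$ from Lemmas~\ref{l.scales} and~\ref{l.modulus} with $p=28/\tau$. Take $\delta$ from Lemma~\ref{l.onestep} with $\Lambda=5\Lambda_0$. Finally choose $j$ with $3^{-\alpha_0j}\le\delta$ and $3^{-4j}\le\delta$, and set $J:=4j+2$.

Call a scale $n\in[N/4,N/2]$ \emph{useful} if
\[
P_{n-4}=\tfrac1{81}P_n,\qquad\int_{P_n}e\le\Lambda_0\int_{P_{n-4}}e,\qquad\cK(\tfrac19P_n)\le k_0,\qquad\omega_j(\tfrac19P_n)\le3^{-\alpha_0j}.
\]
Let $\mathcal G$ be the event that $a_n,a_n^*\in[3^{-N/4},3^{5N}]$ for all $0\le n\le N$ and that at least $\tau N$ scales are useful.

\step2 We claim that
\begin{equation}\label{e.exception}
\E\bigl[(ee^*)^{1/2}\mathbf 1_{\mathcal G^c}\bigr]\le C3^{-cN}.
\end{equation}
If $F$ is the event that a given $a_n$ lies outside the stated interval, then $\E[e\mathbf 1_F]=\E[a_n\mathbf 1_F]\le C3^{-N/4}$ by \eqref{e.crude}. The same holds for $a_n^*$. By the Cauchy--Schwarz inequality, these events contribute at most $CN3^{-N/8}$. Outside them, $\int_{P_N}e\le3^{7.5N}\int_{P_0}e$. By telescoping, the second condition then fails for at most $\tau N$ scales.

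The first condition has probability $9^{-4}$, and it involves independent choices for scales which are at least four apart. So it holds for at least $4\tau N$ scales, outside an event of probability $C3^{-cN}$ which is independent of $e(0)$ and $e^*(0)$.

For the last two conditions we fix the grids and apply Lemmas~\ref{l.scales} and~\ref{l.modulus}, the latter along a residue class modulo $4j$. Each of these conditions fails for $\tau N$ or more scales with probability at most $2^N3^{-p\tau N/4}\le3^{-6N}$. By \eqref{e.crude}, these events contribute at most $C3^{-N}$. This proves \eqref{e.exception}.

\step3 Contraction on useful scales. For $\theta>0$, call a square $P$ \emph{contracting} if its $9^J$ equal subsquares $P'$ satisfy
\[
9^{-J}\sum_{P'}\bigl((e)_{P'}(e^*)_{P'}\bigr)^{1/2}\le(1-\theta)\bigl((e)_P(e^*)_P\bigr)^{1/2}.
\]
With $\theta=0$ this inequality always holds. We show that, for a fixed $\theta>0$, on $\mathcal G$ the square $P_n$ is contracting whenever $n$ is useful.

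Use the coordinates of $Q=\frac19P_n$, which has side $R=3^{n-2}$, so that $P_n$ becomes $\cu_2$. Put $s:=\lambda R^{2-\gamma}\le3^{-3N/4}$. Then $|L_Qu|\le2s$ and $\mu_u(\cu_2)=81sa_n$. By \eqref{e.replace}, $u$ differs in $\cu_2$ from a solution by a function of energy at most $Cs^2\le C3^{-N/2}\mu_u(\cu_2)$. The same is true of $u^*$.

Multiply $u$ and $u^*$ by constants so that $\mu_u(\cu_{-2})=2$ and $\mu_{u^*}(\cu_2)=\mu_u(\cu_2)\le2\Lambda_0$. Their energy measures on $\cu_2$ are then within $C3^{-N/4}$, in total variation, of those of two solutions. Lemma~\ref{l.onestep} applies to these solutions and gives $\sum_{P'}|\mu_u(P')-\mu_{u^*}(P')|\ge\delta/2$. Any two probability vectors satisfy $\sum(p_iq_i)^{1/2}\le1-\frac18(\sum|p_i-q_i|)^2$. So $P_n$ is contracting with $\theta:=\delta^2/(128\Lambda_0^2)$.

\step4 Conclusion. For each residue $i$ modulo $J$, let $N_i(x)$ count the scales $n\in[N/4,N/2]$ in this class for which $P_n(x)$ is contracting. Subdividing $P_N$ successively gives
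\[
\fint_{P_N}(ee^*)^{1/2}(1-\theta)^{-N_i}\le(a_Na_N^*)^{1/2}.
\]
Taking expectations, $\E[(ee^*)^{1/2}(1-\theta)^{-N_i}]\le1$. On $\mathcal G$ we have $N_i(0)\ge\tau N/J$ for some $i$. Hence $\E[(ee^*)^{1/2}\mathbf 1_{\mathcal G}]\le J(1-\theta)^{\tau N/J}$. Together with \eqref{e.exception}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
We first compare two choices $(\nu_0,\eta_0)$ and $(\nu_1,\eta_1)$ at the same $\ep$. After the change of variables $x=\ep y$, the operator $(1-L^\ep)^{-1}$ becomes $\lambda(\lambda-L)^{-1}$ with $\lambda=\ep^{2-\gamma}$. For $s\in[0,1]$, let $L_s$ be the generator for the linear interpolation $(\nu_s,\eta_s)$, and let $u_s,u_s^*$ be the corresponding functions in Proposition~\ref{p.singular}. Put $\dot\nu:=\nu_1-\nu_0$ and $\dot\psi:=\Psi*(\eta_1-\eta_0)$. The latter is a stationary Gaussian field of bounded variance, and
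\[
(\lambda-L_s)(u_t-u_s)=(t-s)\nabla\cdot\bigl(\dot\nu\nabla u_t-\dot\psi\nabla^\perp u_t\bigr).
\]
Testing with $u_t-u_s$ shows that $t\mapsto\nabla u_t$ is continuous in $L^2(\P)$. Testing with $u_s^*$ then gives
\[
\frac d{ds}\E[f^*u_s]=-\lambda^{-1}\E\bigl[\nabla u_s^*\cdot(\dot\nu\nabla u_s-\dot\psi\nabla^\perp u_s)\bigr].
\]
By \eqref{e.crude} and the Gaussian tail of $\dot\psi$, the event $\{|\dot\psi|>|\log\ep|\}$ contributes at most $C\ep$. So Proposition~\ref{p.singular} bounds the derivative by $C\ep^\alpha$, after decreasing $\alpha$. Integrating in $s$, with $f^*=\operatorname{sign}(u_1-u_0)$, yields
\begin{equation}\label{e.compare}
\E|u_1-u_0|\le C\ep^\alpha .
\end{equation}
For $t\in[\frac13,1]$, the operator $L^{t\ep}$ equals $L^\ep$ with $(\nu,\eta)$ replaced by $(\nu t^\gamma,t^{-2}\eta(\cdot/t))$. So \eqref{e.compare} compares the resolvents at $\ep$ and at $t\ep$. Summing a geometric series gives the limit $u$ and the rate. By \eqref{e.compare} again, $u$ does not depend on $(\nu,\eta)$.
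\end{proof}

\section{The scaling limit}\label{s.process}

In this section we prove the three assertions of Theorem~\ref{t.A}.

\subsection{Bounds on the displacement}

\begin{proof}[Proof of \eqref{e.msd}]
Let $t\ge1$, $\lambda=1/t$ and $3^N\le t^{1/(2-\gamma)}<3^{N+1}$. Put $\phi:=(\lambda-L)^{-1}\f_1$ and
\[
\mathsf D:=\lambda\E[\phi^2]+\nu\E[|\nabla\phi|^2]=\E[\f_1\phi].
\]
The function $x_1+\phi$ satisfies $L(x_1+\phi)=\lambda\phi$. So \eqref{e.poincare} and H\"older's inequality give, for $0\le n\le N$,
\[
\E\bigl[\osc(\phi,\cu_n)^{3/2}\bigr]^{2/3}\le C3^n+C3^{(1-\gamma/2)n}\mathsf D^{1/2}.
\]
The average of $\f_1=-\partial_2\psi$ over a square of side $3^n$ is Gaussian, with standard deviation at most $C3^{(\gamma-1)n}$. Let $T_n:=\E[(\f_1)_{\cu_n}(\phi)_{\cu_n}]$ and $T_{-1}:=\mathsf D$. By stationarity, for $1\le n\le N$ the difference $T_{n-1}-T_n$ is the average of $\E[(\f_1)_{Q}((\phi)_{Q}-(\phi)_{\cu_n})]$ over the nine subsquares $Q$ of $\cu_n$. For $n=0$ it equals $\E[(\f_1(\phi-(\phi)_{\cu_0}))_{\cu_0}]$. Therefore
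\[
|T_{n-1}-T_n|\le C3^{\gamma n}+C3^{\gamma n/2}\mathsf D^{1/2},\qquad
|T_N|\le C3^{(\gamma-1)N}(t\mathsf D)^{1/2}\le C3^{\gamma N/2}\mathsf D^{1/2}.
\]
Summing, we obtain $\mathsf D\le C3^{\gamma N}$. By It\^o's formula,
\[
\int_0^t\f_1(X_s)\,ds=\lambda\int_0^t\phi(X_s)\,ds+\phi(X_0)-\phi(X_t)+\sqrt{2\nu}\int_0^t\nabla\phi(X_s)\cdot dW_s .
\]
The environment seen from the particle is stationary, so the right side has annealed second moment at most $Ct\mathsf D$. The same argument applies to $\f_2$. For $t\le1$ we use the trivial bound $Ct^2$ instead. Thus
\begin{equation}\label{e.drift}
\E\,\bE^0\Bigl|\int_s^t\f(X_r)\,dr\Bigr|^2\le C(t-s)^{2/(2-\gamma)}\qquad\text{for all }0\le s\le t,
\end{equation}
which implies \eqref{e.msd}.
\end{proof}

\begin{proof}[Proof of \eqref{e.spread}]
Put $r:=\delta t^{1/(2-\gamma)}$ and $q(x,s):=\sup_y\bP^x[|X_s-y|\le r]$. For $s\le t$, the Markov property gives $q(0,t)\le\bE^0[q(X_{t-s},s)]$. By stationarity, $\bar q:=\E[q(0,t)]\le\E[q(0,s)]$.

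Let $n:=\lceil\delta^{-2+\gamma/2}\rceil\le2t$ and $s_i:=it/n$ for $0\le i<n$. Choose measurably a point $y_i$ which attains the supremum in $q(0,s_i)$, and let $U:=\bigcup_iB_{3r}(y_i)$. Then $|U|\le a:=9\pi nr^2$. By \eqref{e.drift} and Chebyshev's inequality, for $s\in[s_i,s_i+t/n]$,
\[
\E\,\bP^0[X_s\in U]\ge\bar q-Cn^{-2/(2-\gamma)}\delta^{-2}\ge\bar q-C\delta^{\gamma/2}.
\]
On the other hand, fix $p>2/\gamma$. We use \eqref{e.green}, together with $G\le a^{-\gamma/2}+a^{(p-1)\gamma/2}G^p$ in the region $|y|^2\ge a$, to get
\[
\int_0^t\E\,\bP^0[X_s\in U]\,ds\le\E\int_UG(0,y)\,dy\le Ca^{1-\gamma/2}\le Ct(n\delta^2)^{1-\gamma/2}\le Ct\delta^{\gamma/4}.
\]
The last two displays prove \eqref{e.spread}.
\end{proof}

\subsection{Convergence of the quenched laws}

We use the Trotter--Kato theorem \cite[Chapter III.4]{EN} in the following form. If the resolvents at $\lambda=1$ of a sequence of strongly continuous contraction semigroups converge strongly, then they do so for every $\lambda>0$, and the limits have a common range. If this range is dense, the semigroups converge strongly.

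\begin{proof}[Proof of \eqref{e.limit}]
The bound \eqref{e.drift} is invariant under the rescaling, and its exponent $2/(2-\gamma)$ exceeds $1$. The martingale part of the diffusion generated by $L^\ep$ tends to zero. By Kolmogorov's criterion, the annealed laws $\E[\bP_\ep]$ are tight. Hence so are the laws of the random measures $\bP_\ep$.

Fix $0<t_1<\dots<t_l$ and $p_1,\dots,p_l\in\R^2$. Enlarge the probability space by independent uniform phases $\vartheta_j$, so that the fields $f_j(x):=\exp(\mathrm i\,p_j\cdot x+\mathrm i\vartheta_j)$ are stationary. Let $S^\ep_t$ be the semigroup generated by $L^\ep$ on square integrable stationary fields. By Theorem~\ref{t.B}, its resolvent converges strongly, to a limit which does not depend on $(\nu,\eta)$. If $f$ is stationary, bounded and uniformly Lipschitz, then \eqref{e.drift} shows that $\lambda(\lambda-L^\ep)^{-1}f\to f$ in $L^2(\P)$ as $\lambda\to\infty$, uniformly in $\ep\le1$. Such $f$ are dense, so the limiting resolvent has dense range. Therefore $S^\ep_t$ converges strongly. By the Markov property,
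\[
\int\prod_{j=1}^lf_j(X_{t_j})\,d\bP_\ep=S^\ep_{t_1}\bigl(f_1S^\ep_{t_2-t_1}(f_2\cdots S^\ep_{t_l-t_{l-1}}f_l)\bigr)(0)
\]
converges in $L^2(\P)$.

Removing the phases, we see that every finite-dimensional characteristic function of $\bP_\ep$ converges in probability, to a limit which does not depend on $(\nu,\eta)$. Countably many of these determine a measure on path space. So every limit in law of the pair $(\bP_\ep,\bP_{\ep'})$, as $\ep,\ep'\to0$, is supported on the diagonal, even if the two measures are defined with different $(\nu,\eta)$. Thus $\bP_\ep$ is Cauchy in probability for the Prokhorov metric. Its limit $\bP_\Psi$ is a measurable function of $\Psi$ and does not depend on $(\nu,\eta)$.
\end{proof}

\end{document}
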